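\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}
\usepackage[utf8]{inputenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathbb{M}}
\newcommand{\malg}{\mathbb{M}_{\mathrm{alg}}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\na}{\mathsf{na}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\diamant}{\medskip\begin{center}$\diamond$\end{center}\medskip}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
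\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Lyapunov spectra of degenerating linear representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a random walk with finite first moment on a finitely generated group, and a meromorphic family of representations of this group into $\mathrm{GL}(d,\mathbb C)$. We prove that near a pole every Lyapunov exponent, once rescaled, converges to its non-Archimedean counterpart. Dujardin and Favre obtained this for $\mathrm{SL}(2,\mathbb C)$ under a stronger moment condition, and asked about higher dimensions and about the error term. We show that in general there is no rate of convergence, whereas under an exponential moment condition the error is bounded for families defined over $\overline{\mathbb Q}$. The main tool is that the limit defining the Lyapunov exponent is uniform, after rescaling, on the whole representation variety. This also handles arbitrary degenerating sequences, and yields the log-H\"older continuity of the Lyapunov spectrum in every dimension.
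\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Throughout this paper $G$ is a group with a finite symmetric generating set $S$, and $\mu$ is a probability measure on $G$. We write $\abs g$ for the word length of $g$, with the convention that the identity has length $1$. Three integrability conditions will occur, and the first one is always in force:
\begin{itemize}
\item[(M)] $\int\abs g\,d\mu(g)<\infty$;
\item[(M${}^+$)] $\int\abs g^p\,d\mu(g)<\infty$ for some $p\in(1,2]$;
\item[(M${}^{\exp}$)] $\int e^{\delta\abs g}\,d\mu(g)<\infty$ for some $\delta>0$.
\end{itemize}
Let $\gamma_1,\gamma_2,\ldots$ be independent random elements with law $\mu$, and put $g_n=\gamma_n\cdots\gamma_1$. The \emph{Lyapunov exponents} $\chi_1(\rho)\geq\cdots\geq\chi_d(\rho)$ of a representation $\rho:G\to\GL(d,\C)$ are determined by
\begin{equation}\tag{1}\label{eq:def}
\chi_1(\rho)+\cdots+\chi_r(\rho)=\lim_{n\to\infty}\frac1n\,\sE\log\norm{\wedge^r\rho(g_n)},\qquad 1\leq r\leq d,
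\end{equation}
where $\norm\cdot$ is the Hermitian operator norm. We abbreviate $\chi_1$ to $\chi$.

These numbers depend continuously on $\rho$ at irreducible representations, by Furstenberg and Kifer \cite{FK}. When $\mu$ has finite support they are continuous everywhere, by Bocker and Viana \cite{BV} for $d=2$ and by Avila, Eskin and Viana \cite{AEV} in general. Our subject is their behavior when $\rho$ goes to infinity.

\medskip

Let $\mm$ be the field of germs of meromorphic functions at $0\in\C$, with the absolute value $\abs f_\na=\exp(-\ord_{t=0}f)$. A representation $\rho:G\to\GL(d,\mm)$ is the same thing as a holomorphic family $(\rho_t)$ of complex representations, defined for small $t\neq0$, with at worst a pole at the origin. We set $\chi_i(t)=\chi_i(\rho_t)$. Using in \eqref{eq:def} the norm $\norm{(a_{ij})}_\na=\max\abs{a_{ij}}_\na$, we also obtain the \emph{non-Archimedean Lyapunov exponents} $\chi_{i,\na}$ of the family.

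Dujardin and Favre \cite[Theorem A]{DF} proved that $\chi_1(t)/\log\abs t^{-1}$ tends to $\chi_{1,\na}$ when $\rho$ takes its values in $\SL(2,\mm)$, the support of $\mu$ generates $G$, and (M${}^+$) holds. They asked whether the error term can be estimated, and whether their results extend to higher dimensions. For the Lyapunov exponents, our first theorem settles the second question and removes all the extra assumptions.

\begin{mthm}\label{Thm:main}
Assume (M), and let $\rho:G\to\GL(d,\mm)$ be an arbitrary representation. Then for every $1\leq i\leq d$,
\[
\frac{\chi_i(t)}{\log\abs t^{-1}}\longrightarrow\chi_{i,\na}\quad\text{as }t\to0.
\]
\end{mthm}

The proof in \cite{DF} rests on stationary measures on the Berkovich projective line, together with a separate study of elementary subgroups. We take another route. For fixed $n$, the expectation in \eqref{eq:def}, divided by $\log\abs t^{-1}$, clearly converges to its non-Archimedean analogue. So the problem is to exchange the limits $n\to\infty$ and $t\to0$, and it turns out that such an exchange is always legitimate. Let us measure the size of a complex representation by
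\[
\Lambda(\rho)=1+\max_{s\in S}\log\norm{\rho(s)}\geq1.
\]

\begin{mthm}\label{Thm:uniform}
Assume (M) and fix $d\geq1$. There is a sequence $\e_n\to0$ such that for every representation $\rho:G\to\GL(d,\C)$ and every $n\geq1$,
\[
0\leq\frac1n\,\sE\log\norm{\rho(g_n)}-\chi(\rho)\leq\e_n\,\Lambda(\rho).
\]
Under (M${}^+$) one can take $\e_n=Cn^{-\theta}$, where $C,\theta>0$ depend only on $(G,S,\mu,d)$.
\end{mthm}

Here is the idea of the proof. Suppose that the norms of the random products grow at a steady rate $a$ up to time $n$. We then construct a seminorm on $\C^d$ for which \emph{every} vector has a definite chance of growing at rate $a$ during $n$ steps. Starting a new attempt each time the vector falls behind, we find that $\chi(\rho)$ is nearly as large as $a$. Consequently the excess of $\log\norm{\rho(g_n)}$ over $n\chi(\rho)$ cannot build up at a steady rate, and its size per step drops by a definite factor from one time scale to the next. The constants are uniform in $\rho$ because polynomial rings are Noetherian.

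Since Theorem \ref{Thm:uniform} makes no reference to a family, it applies to any kind of degeneration.

\begin{mcor}\label{Cor:sequences}
Assume (M). Let $\rho_k:G\to\GL(d,\C)$ be representations and let $\Lambda_k>0$ satisfy $\Lambda(\rho_k)=O(\Lambda_k)$. Suppose that $\Lambda_k^{-1}\log\norm{\rho_k(g)}$ converges to a limit $\lambda(g)$ for every $g\in G$. Then
\[
\lim_{k\to\infty}\frac{\chi(\rho_k)}{\Lambda_k}=\lim_{n\to\infty}\frac1n\,\sE\,\lambda(g_n).
\]
\end{mcor}

With $\Lambda_k=\Lambda(\rho_k)$, every sequence has a subsequence of this kind. If $\Lambda_k\to\infty$, the right hand side is the exponent of a limiting representation over a non-Archimedean field, as in \cite{Par}. With $\Lambda_k=1$ we get the continuity of the exponents under (M) alone, and the polynomial rate makes this quantitative.

\begin{mcor}\label{Cor:holder}
Assume (M${}^+$) and fix $d\geq1$. There is $\theta>0$ with the following property. For every $\Lambda$ there is $C$ such that if $\Lambda(\rho),\Lambda(\rho')\leq\Lambda$ and $\max_{s\in S}\norm{\rho(s)-\rho'(s)}\leq\delta\leq1/2$, then
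\[
\abs{\chi_i(\rho)-\chi_i(\rho')}\leq C\,(\log\delta^{-1})^{-\theta},\qquad 1\leq i\leq d.
\]
\end{mcor}

We now turn to the first question of \cite{DF}. The error $\chi_1(t)-\chi_{1,\na}\log\abs t^{-1}$ is always bounded from above. From below, nothing better than Theorem \ref{Thm:main} is true, even for two matrices of size $2$.

\begin{mthm}\label{Thm:no rate}
Let $G$ be the free group on $\mathsf a,\mathsf b$ and let $\mu=\frac12(\delta_{\mathsf a}+\delta_{\mathsf b})$. For every function $\omega:(0,1)\to\R_+$ tending to $0$ at $0$, there are a non-elementary representation $\rho:G\to\SL(2,\R[t,t^{-1}])$ and positive numbers $t_k\to0$ such that
\[
\chi_1(t_k)\leq\big(\chi_{1,\na}-\omega(t_k)\big)\log t_k^{-1}.
\]
In particular the error term can be unbounded.
\end{mthm}

These examples involve a Liouville-type parameter, and the phenomenon disappears for algebraic coefficients. Let $\malg\subset\mm$ be the subfield of germs that are algebraic over $\Q(t)$. It contains $\overline\Q(t)$.

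\begin{mthm}\label{Thm:algebraic}
Assume that $\mu$ satisfies (M${}^{\exp}$) and that its support generates $G$. Let $\rho:G\to\GL(d,\malg)$ be a representation. Then for every $i$,
\[
\chi_i(t)=\chi_{i,\na}\log\abs t^{-1}+O(1)\quad\text{as }t\to0.
\]
If moreover $r=d$ or $\chi_{r,\na}>\chi_{r+1,\na}$, there are $c_r\in\R$ and $\alpha>0$ such that
\begin{equation}\tag{2}\label{eq:expansion}
\sum_{i=1}^r\chi_i(t)=\Big(\sum_{i=1}^r\chi_{i,\na}\Big)\log\abs t^{-1}+c_r+O(\abs t^\alpha).
\end{equation}
\end{mthm}

\diamant

The closest result to Corollary \ref{Cor:sequences} that we know is due to Azemar, Gadre, Gou\"ezel, Haettel, Lessa and Uyanik \cite{AGGHLU}. They prove that the drift is lower semicontinuous along a converging sequence of actions on Gromov hyperbolic spaces, provided that the limit is non-elementary. This covers degenerations in $\SL(2,\C)$ with a non-elementary limit, but not higher rank.

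In dimension two, pointwise log-H\"older continuity was proved by Tall and Viana \cite{TV}, and its extension to all dimensions is raised as a problem in \cite{AEV}. Recently Barrientos \cite{Barr} obtained pointwise H\"older continuity when the top exponent is simple. See also \cite{BSTV}, and \cite{LV} for semisimple laws with a one-point spectrum. Corollary \ref{Cor:holder} needs no assumption on the spectrum or on invariant subspaces. On the other hand it concerns a fixed measure on a finitely generated group, so it does not contain the results of \cite{AEV,TV,Barr} on general compactly supported laws.

For rational maps, the analogue of Theorem \ref{Thm:main} is treated in all dimensions by Favre \cite{Fav}, and effective error terms under extra hypotheses are given in \cite{IJM}. DeMarco and Okuyama \cite{DO} found unbounded error terms in that setting, and observed that their construction fails over number fields. Theorems \ref{Thm:no rate} and \ref{Thm:algebraic} display the same contrast for random products. The example behind Theorem \ref{Thm:no rate} deforms a pair made of a projection and a rotation, which is discussed in the introduction of \cite{AEV}.

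Two questions are left open.
\begin{enumerate}
\item What is the best exponent $\theta$ in Theorem \ref{Thm:uniform}? Ours depends on $\mu$ and $d$. The simple random walk on the powers of $\diag(2,1/2)$ shows that one cannot do better than $1/2$ in general.
\item In Theorem \ref{Thm:algebraic}, does $\chi_i(t)-\chi_{i,\na}\log\abs t^{-1}$ converge when $\chi_{i,\na}$ is a multiple exponent? We only prove that it is bounded.
\end{enumerate}

\diamant

Section \ref{sec:seminorms} contains the linear algebra that we need. Theorem \ref{Thm:uniform} is proved in Section \ref{sec:random}. In Section \ref{sec:leading} we deduce Theorem \ref{Thm:main} and the two corollaries. Theorems \ref{Thm:no rate} and \ref{Thm:algebraic} are proved in Section \ref{sec:error}.

\section{Seminorms adapted to a representation}\label{sec:seminorms}

In this section and the next one, $\rho$ is a representation of $G$ into $\GL(d,\C)$. We write $\Lambda=\Lambda(\rho)$ and $D=d^2$. The letters $C$ and $c$ denote positive constants that may depend on $(G,S,\mu,d)$, but \emph{never on $\rho$}. Note that $\norm{\rho(g)^{\pm1}}\leq e^{\Lambda\abs g}$, so that $\abs{\chi(\rho)}\leq C\Lambda$.

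Let $\Gamma\subset G$ be the monoid generated by the support of $\mu$. The linear span $\cR$ of $\rho(\Gamma)$ is a unital algebra of dimension at most $D$. By the Cayley--Hamilton theorem it contains $\rho(g)^{-1}$ for every $g\in\Gamma$.

\subsection{A uniform spanning set}

\begin{lem}\label{lem:span}
There is a finite set $U\subset\Gamma$, containing the identity and independent of $\rho$, such that for every $g\in\Gamma$ one can write
\[
\rho(g)=\sum_{u\in U}c_u\,\rho(u)\quad\text{with}\quad\sum_{u\in U}\abs{c_u}\leq e^{C\Lambda\abs g}.
\]
\end{lem}

\begin{proof}
We use division with weighted norms, as in the classical division theorems of analytic geometry. Let $P=\C[X_1,\ldots,X_m]$ be the ring of polynomials in the entries of generic $d\times d$ matrices indexed by $S$. Every $\rho$ defines a point of $\C^m$. For $g\in\Gamma$, a shortest word representing $g$ gives a matrix $M_g\in P^D$ whose value at $\rho$ is $\rho(g)$. Let $\mathcal M\subset P^D$ be the submodule generated by all the $M_g$, $g\in\Gamma$.

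Order the monomials $X^\alpha e_i$ of $P^D$ lexicographically by $(i,\alpha_1,\ldots,\alpha_m)$. Let $F_1,\ldots,F_l$ be a monic Gr\"obner basis of $\mathcal M$ (see \cite[Chap.~15]{Eis}). Choose a finite set $U\subset\Gamma$ containing the identity, such that each $F_j$ is a $P$-linear combination of the $M_u$, $u\in U$.

Give $X_i$ the weight $B^{m-i}$ and $e_i$ the weight $iB^m$. If the integer $B$ is large, the leading monomial of each $F_j$ has larger weight than its other monomials. For $F$ in $P$ or $P^D$, let $\norm F_r$ be the sum over its terms of $\abs{\text{coefficient}}\cdot r^{\text{weight}}$. There is $r_0\geq2$ such that, for $r\geq r_0$, the non-leading terms of each $F_j$ have total norm at most half that of its leading term.

The leading term $T$ of a nonzero $F\in\mathcal M$ is the product of a term $Q\in P$ with the leading term of some $F_j$. Then $F-QF_j$ has a smaller leading monomial than $F$, and
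\[
\norm{F-QF_j}_r\leq\norm F_r-\tfrac12\norm T_r\leq\norm F_r-\tfrac12\norm Q_r.
\]
After finitely many such steps we get $F=\sum Q_jF_j$ with $\sum\norm{Q_j}_r\leq2\norm F_r$.

Apply this to $F=M_g$ and $r=r_0e^\Lambda$. We have $\norm{M_g}_r\leq r^{C\abs g}$. The coordinates of $\rho$ have modulus at most $r$, so $\abs{Q_j(\rho)}\leq\norm{Q_j}_r$. Finally, the fixed polynomials expressing the $F_j$ in terms of the $M_u$ are bounded by $e^{C\Lambda}$ at $\rho$.
\end{proof}

\subsection{Adapted seminorms}\label{subs:adapted}

For $x\in\cR$, let $\norm x_U$ be the minimum of $\sum\abs{c_u}$ over all expressions $x=\sum_{u\in U}c_u\rho(u)$. Put
\[
\norm x_\cR=\max_{u\in U}\norm{\rho(u)x}_U.
\]
This is the operator norm of $y\mapsto yx$ acting on $(\cR,\norm\cdot_U)$. So it is submultiplicative, and the identity has norm $1$. Moreover
\begin{equation}\label{eq:compare}
\norm x\leq e^{C\Lambda}\norm x_\cR\quad(x\in\cR),\qquad\norm{\rho(g)^{\pm1}}_\cR\leq e^{C\Lambda\abs g}\quad(g\in\Gamma).
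\end{equation}
The first bound follows from $\norm x_U\leq\norm x_\cR$. The bound for $\rho(g)$ follows from Lemma \ref{lem:span}. For the inverse, the Cayley--Hamilton theorem expresses $\rho(g)^{-1}$ as a polynomial of degree less than $d$ in $\rho(g)$, with coefficients bounded by $2^de^{d\Lambda\abs g}$.

To a seminorm $N_0$ on $\C^d$ we associate the seminorm
\begin{equation}\label{eq:N}
N(v)=\max_{u\in U}N_0(\rho(u)v).
\end{equation}
It follows from the definitions that
\begin{equation}\label{eq:N bound}
N_0\leq N\quad\text{and}\quad N(xv)\leq\norm x_\cR N(v)\quad(x\in\cR,\ v\in\C^d).
\end{equation}
Replacing $N_0$ by $N$ is reminiscent of the choice of an invariant lattice in Ribet's lemma \cite{Rib}.

We now explain how $N_0$ will be chosen. For a bounded set $\Sigma$ of matrices, let $\Sigma^j$ be the set of products of $j$ elements of $\Sigma$, and write $\norm\Sigma=\sup_{x\in\Sigma}\norm x$. The joint spectral radius $\mathfrak R(\Sigma)=\lim\norm{\Sigma^j}^{1/j}$ does not depend on the norm.

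\begin{thm}[{Bochi \cite[Theorem A]{Boc}}]\label{thm:bochi}
For every $m\geq1$ there is $C(m)$ such that, for every bounded set $\Sigma$ of complex $m\times m$ matrices and for the operator norm associated to any norm on $\C^m$,
\[
\norm{\Sigma^m}\leq C(m)\,\mathfrak R(\Sigma)\norm\Sigma^{m-1}.
\]
\end{thm}

The next lemma is a weak form of the existence of extremal norms \cite{Bar}.

\begin{lem}\label{lem:extremal}
Let $\Sigma\subset\cR$ be a finite set with $\norm\Sigma_\cR\leq e^R$ and $\norm{\Sigma^D}_\cR\geq e^{-R}$. Then there is a nonzero seminorm $N_0$ on $\C^d$ such that
\[
\max_{x\in\Sigma}N_0(xv)\geq c\,e^{-DR}N_0(v)\quad\text{for all }v\in\C^d.
\]
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:bochi} to the right multiplications by elements of $\Sigma$ on $(\cR,\norm\cdot_U)$. As $\dim\cR\leq D$, we get $\norm{\Sigma^D}_\cR\leq C\,\mathfrak R(\Sigma)\norm\Sigma_\cR^{D-1}$. Hence $z:=\mathfrak R(\Sigma)/2\geq c\,e^{-DR}$. The norms
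\[
N^{(k)}(v)=\max_{0\leq j\leq k}\ \max_{x\in\Sigma^j}z^{-j}\norm{xv}
\]
satisfy $N^{(k)}(v)\leq\max\big(\norm v,\ z^{-1}\max_{x\in\Sigma}N^{(k)}(xv)\big)$. Since $z<\mathfrak R(\Sigma)$, the maximum $m_k$ of $N^{(k)}$ on the unit sphere tends to infinity. The functions $N^{(k)}/m_k$ are $1$-Lipschitz, and any of their limit points for locally uniform convergence is a suitable $N_0$.
\end{proof}

\subsection{Deep points}

Let $X$ be a random variable with countably many values in a complex vector space $V$ of dimension at most $D$, and let $0<\eta<1/4$. We call $x\in V$ \emph{$\eta$-deep} if
\[
\sP\big(D\,q(X)\geq q(x)\big)\geq\eta\quad\text{for every seminorm $q$ on $V$}.
\]
This is a variant of the halfspace depth used in statistics.

\begin{lem}\label{lem:deep}
The probability that $X$ is not $\eta$-deep is at most $4D\eta$.
\end{lem}

\begin{proof}
Let $k=\lfloor1/(2\eta)\rfloor$ and let $X_0,\ldots,X_k$ be independent copies of $X$. Call an index $i$ \emph{exceptional} if $X_i$ is not a linear combination of at most $D$ of the other $X_j$ with coefficients of modulus at most $1$. Extract from the $X_j$ a basis of their span whose determinant has maximal modulus. By Cramer's rule, only the indices of this basis can be exceptional. By symmetry, $0$ is therefore exceptional with probability at most $D/(k+1)\leq2D\eta$.

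Suppose now that $X_0=x$ is not $\eta$-deep, and let $q$ be a seminorm witnessing this. With conditional probability at least $1-k\eta\geq1/2$, we have $Dq(X_j)<q(x)$ for all $1\leq j\leq k$. In that case $0$ is exceptional. The lemma follows.
\end{proof}

\section{Random products of matrices in $\GL(d,\C)$}\label{sec:random}

This section is devoted to Theorem \ref{Thm:uniform}. For $j\leq n$ we write $g_{n,j}=\gamma_n\cdots\gamma_{j+1}$, so that $g_n=g_{n,j}\,g_j$ and $g_{n,n}$ is the identity. We also set
\[
\ell_n=\sE\max_{1\leq j\leq n}\abs{\gamma_j}\geq1.
\]
Under (M) we have $\ell_n=o(n)$, and under (M${}^+$) we have $\ell_n\leq Cn^{1/p}$.

\subsection{Restarting the walk}

Let $N$ be a nonzero seminorm on $\C^d$ such that, for some $K>0$,
\begin{equation}\label{eq:K}
e^{-K\abs g}N(v)\leq N(\rho(g)v)\leq e^{K\abs g}N(v)\qquad(g\in\Gamma,\ v\in\C^d).
\end{equation}
On the set $\{N>0\}$ we have the cocycle $\sigma(g,v)=\log\big(N(\rho(g)v)/N(v)\big)$. In the following lemma $U$ may be any finite subset of $\Gamma$, and $C$ depends only on $\mu$ and $U$.

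\begin{lem}\label{lem:restart}
Let $n\geq1$, $\abs a\leq K$, $R\geq0$ and $\eta>0$. Suppose that for every $v$ with $N(v)>0$ there is $u\in U$ such that
\[
\sP\big(\sigma(g_j,\rho(u)v)\geq aj-R\ \text{ for all }0\leq j\leq n\big)\geq\eta.
\]
Then for every such $v$ and every $m\geq n$,
\begin{equation}\label{eq:restart}
\frac1m\,\sE\,\sigma(g_m,v)\geq a-\frac{C(R+K\ell_n)}{\eta n}.
\end{equation}
The same lower bound holds for $\chi(\rho)$.
\end{lem}

\begin{proof}
Write each $u\in U$ as a word in the support of $\mu$. There are $p_0>0$ and $k_0$ such that the walk starts by spelling any given one of these words with probability at least $p_0$, and such that the lengths of the letters of each word add up to at most $k_0$. Put $R'=R+2Kk_0$. Letting the walk spell $u$ first, we see that for every $v$ with $N(v)>0$,
\begin{equation}\label{eq:attempt}
\sP\big(\sigma(g_j,v)\geq aj-R'\ \text{ for all }0\leq j\leq n\big)\geq p_0\eta.
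\end{equation}

We define stopping times inductively, starting from $T_0=0$. Put $v_k=\rho(g_{T_k})v$. Let $T_{k+1}$ be the first $j\in(T_k,T_k+n]$ such that $\sigma(g_{j,T_k},v_k)<a(j-T_k)-R'$, or $T_k+n$ if there is none. By \eqref{eq:attempt}, conditionally on the past at time $T_k$, the expectation of $T_{k+1}-T_k$ is at least $p_0\eta n$. Looking one step back and using \eqref{eq:K}, we find that for $T_k<j\leq T_{k+1}$,
\[
\sigma(g_{j,T_k},v_k)\geq a(j-T_k)-W_k,\quad\text{where}\quad W_k=R'+K+K\max_{T_k<i\leq T_k+n}\abs{\gamma_i}.
\]
The conditional expectation of $W_k$ is $R'+K+K\ell_n\leq C(R+K\ell_n)$.

Let $M$ be the number of indices $k\geq0$ with $T_k<m$. The event $\{k<M\}$ is determined at time $T_k$, so $p_0\eta n\,\sE M\leq\sE T_M\leq m+n\leq2m$. By the cocycle relation $\sigma(g_m,v)\geq am-\sum_{k<M}W_k$. Therefore
\[
\sE\,\sigma(g_m,v)\geq am-C(R+K\ell_n)\,\sE M,
\]
which gives \eqref{eq:restart}. For the last assertion, note that $\sigma(g,v)-\log\norm{\rho(g)}$ is bounded from above independently of $g$, and let $m\to\infty$.
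\end{proof}

\subsection{A lower bound for the Lyapunov exponent}

The following criterion is the heart of the proof. It involves only norms of matrices, over a finite time interval.

\begin{prop}\label{prop:criterion}
Let $n\geq1$, $a\in\R$ and $R\geq0$. Suppose that
\begin{enumerate}[(i)]
\item $\sP\big(\log\norm{\rho(g_{n,j})}_\cR\leq a(n-j)+R\ \text{ for all }0\leq j\leq n\big)\geq1-\frac1{8D}$;
\item $\sP\big(\log\norm{\rho(g_{Dn})}_\cR\geq aDn-R\big)\geq\frac12$.
\end{enumerate}
Then $n\,(a-\chi(\rho))\leq C\big(R+(\Lambda+\abs a)\ell_n\big)$.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the event in (i). Consider the $\cR$-valued random variable $X=e^{-an}\rho(g_n)\mathbf 1_{\mathcal E}$, and put $\eta=1/(32D^2)$. By (i) and Lemma \ref{lem:deep}, outside an event of probability at most $1/(4D)$, the event $\mathcal E$ holds and $X$ is $\eta$-deep.

Cut a trajectory of length $Dn$ into $D$ blocks of length $n$. With probability at least $3/4$, every block has these two properties. So this happens for some trajectory that also lies in the event (ii). Its blocks provide a set $\Sigma=\{x_1,\ldots,x_D\}$ of $\eta$-deep points such that $\norm\Sigma_\cR\leq e^R$ and $\norm{x_D\cdots x_1}_\cR\geq e^{-R}$.

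Let $N_0$ be given by Lemma \ref{lem:extremal}, put $z=c\,e^{-DR}$ with the constant $c$ of that lemma, and define $N$ by \eqref{eq:N}. By \eqref{eq:compare} and \eqref{eq:N bound}, condition \eqref{eq:K} holds with $K=C\Lambda+\abs a$.

Let $v$ satisfy $N(v)=1$. Choose $u\in U$ such that $w=\rho(u)v$ satisfies $N_0(w)=1$. Then choose $x\in\Sigma$ with $N_0(xw)\geq z$. We apply the definition of a deep point to the seminorm $y\mapsto N_0(yw)$ on $\cR$. With probability at least $\eta$ we have $N_0(Xw)\geq z/D$. When this occurs, $X\neq0$, so $\mathcal E$ holds. By \eqref{eq:N bound} we then have, for every $j\leq n$,
\[
e^{an}z/D\leq N(\rho(g_n)w)\leq\norm{\rho(g_{n,j})}_\cR\,N(\rho(g_j)w)\leq e^{a(n-j)+R}\,N(\rho(g_j)w).
\]
Since $N(w)\leq e^{C\Lambda}$, this gives $\sigma(g_j,w)\geq aj-(D+1)R-C\Lambda$ for all $j\leq n$. We conclude by Lemma \ref{lem:restart}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:uniform}}

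The lower bound in the theorem follows from subadditivity. For the upper bound, we measure the excess over the asymptotic growth rate by
\[
Y_{n,j}=\log\norm{\rho(g_{n,j})}_\cR-(n-j)\chi(\rho),\qquad Z_{n,j}=\max_{j\leq i\leq n}Y_{n,i}.
\]
We write $Z_n=Z_{n,0}$ and $x_n=\sE Z_n$. Since $Y_{n,n}=0$, the bounds \eqref{eq:compare} give
\begin{equation}\label{eq:Z bound}
0\leq Z_n\leq C\Lambda\sum_{i=1}^n\abs{\gamma_i},\qquad\sE\log\norm{\rho(g_n)}-n\chi(\rho)\leq x_n+C\Lambda.
\end{equation}
So it suffices to estimate $x_n/\Lambda$. For $j\leq i\leq n$, submultiplicativity gives
\begin{equation}\label{eq:subadditive}
Z_{n,j}\leq\max\big(Z_{n,i},\ Y_{n,i}+Z_{i,j}\big)\leq Z_{n,i}+Z_{i,j}.
\end{equation}
In particular $(x_n)$ is subadditive. For fixed $m$, the variables $Z_{im,(i-1)m}$ are independent copies of $Z_m$. We set
\[
W_{k,m}=\max_{0\leq j\leq k}\Big\vert\sum_{i=1}^j\big(Z_{im,(i-1)m}-x_m\big)\Big\vert.
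\]
The next proposition improves the inequality $x_{km}\leq kx_m$ by a definite factor.

\begin{prop}\label{prop:gain}
There are $c_0\in(0,1)$ and $C$, independent of $\rho$, such that for every $m\geq1$ and every positive multiple $k$ of $2D$,
\[
x_{km}\leq(1-c_0)\,kx_m+C\big(\sE W_{k,m}+x_m+\Lambda\ell_{km}\big).
\]
\end{prop}

We postpone its proof and first derive the theorem.

\medskip

\emph{Step 1. The case of a first moment.} The sequence $\bar x_m=\sup_\rho x_m/\Lambda(\rho)$ is finite and subadditive. So $\bar x_m/m$ has a limit $\beta\geq0$, and we must show that $\beta=0$.

Fix $m$. By \eqref{eq:Z bound}, $Z_m/\Lambda$ is dominated by the integrable variable $\zeta=C\sum_{i\leq m}\abs{\gamma_i}$, which does not depend on $\rho$. Split $Z_m/\Lambda$ into two parts according to whether $\zeta\leq B$ or not, and use Doob's $L^2$ inequality for the first part. This gives
\[
\sE W_{k,m}/\Lambda\leq2B\sqrt k+2k\,\sE(\zeta\mathbf 1_{\zeta>B}).
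\]
As $B$ is arbitrary, $\sE W_{k,m}/\Lambda=o(k)$ uniformly in $\rho$. Divide the inequality of Proposition \ref{prop:gain} by $km\Lambda$, take the supremum over $\rho$, and let $k\to\infty$. We obtain $\beta\leq(1-c_0)\bar x_m/m$. Letting $m\to\infty$ shows that $\beta=0$.

\medskip

\emph{Step 2. The polynomial rate.} Assume (M${}^+$) and let $y_m\geq x_m$ be the $L^p$ norm of $Z_m$. Independent centered variables satisfy $\sE\abs{\sum\xi_i}^p\leq2\sum\sE\abs{\xi_i}^p$ when $1\leq p\leq2$, by \cite{vBE}. Together with Doob's inequality, this bounds the $L^p$ norm of $W_{k,m}$ by $Ck^{1/p}y_m$. Hence \eqref{eq:subadditive} and Proposition \ref{prop:gain} give
\begin{align*}
y_{km}&\leq kx_m+Ck^{1/p}y_m,\\
x_{km}&\leq(1-c_0)\,kx_m+Ck^{1/p}y_m+C\Lambda(km)^{1/p}.
\end{align*}
Put $z_m=x_m+\frac{c_0}2y_m$. If we fix a large enough multiple $k$ of $2D$, independently of $\rho$ and $m$, we get
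\[
z_{km}\leq\big(1-\tfrac{c_0}2\big)\,kz_m+C\Lambda(km)^{1/p}.
\]
Choose $0<\theta<1-1/p$ such that $k^{-\theta}>1-c_0/2$. Since $z_1\leq C\Lambda$, iteration gives $z_{k^j}\leq C\Lambda k^{j(1-\theta)}$ for all $j$. Expanding $n$ in base $k$ and using subadditivity, we conclude that $x_n\leq C\Lambda n^{1-\theta}$. \qed

\begin{proof}[Proof of Proposition \ref{prop:gain}]
Write $W=W_{k,m}$ and set
\[
n=\frac{km}{2D},\qquad a=\chi(\rho)+\frac{x_m}m,\qquad H=\frac{kx_m}2=Dn\,(a-\chi(\rho)).
\]
Then $n$ is a multiple of $m$, and $\abs a\leq C\Lambda$. By \eqref{eq:subadditive},
\begin{equation}\label{eq:blocks}
Z_{im,jm}\leq(i-j)x_m+2W\qquad(0\leq j\leq i\leq k).
\end{equation}
For $0\leq j\leq n$, we round $j$ down to a multiple of $m$ and obtain $Y_{n,j}\leq(n-j)x_m/m+x_m+2W$. By Markov's inequality, hypothesis (i) of Proposition \ref{prop:criterion} thus holds for every $R\geq R_0:=x_m+16D\,\sE W$.

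Let $T$ be a median of $Y_{Dn,0}$. Hypothesis (ii) reads $\sP(Y_{Dn,0}\geq H-R)\geq1/2$, so it holds for every $R\geq H-T$. Proposition \ref{prop:criterion} therefore provides a constant $C_1\geq1$ such that
\begin{equation}\label{eq:H}
H\leq C_1\big(\max(R_0,H-T)+\Lambda\ell_n\big).
\end{equation}

If $H\leq2C_1(R_0+\Lambda\ell_n)$, we are done because $x_{km}\leq2H$. Otherwise \eqref{eq:H} forces
\[
T\leq T':=\Big(1-\frac1{2C_1}\Big)H.
\]
Note that $T'\geq0$. The event $\{Y_{2Dn,Dn}\leq T\}$ has probability at least $1/2$. On this event, \eqref{eq:blocks} and the first inequality in \eqref{eq:subadditive} give $Z_{km}\leq T'+H+2W$. In any case $Z_{km}\leq2H+2W$. Taking expectations,
\[
x_{km}\leq2H-\frac H{4C_1}+2\,\sE W=\Big(1-\frac1{8C_1}\Big)kx_m+2\,\sE W.\qedhere
\]
\end{proof}

\begin{rem}
When $\mu$ has finite support, the constants above depend only on $d$, on this support and on a lower bound for the weights. Since $\sE\log\norm{\rho(g_n)}$ is continuous in the matrices and in the weights, we obtain a new proof of \cite[Theorem A]{AEV}, which is the case of finitely many matrices.
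\end{rem}

\section{Degenerations: the leading term}\label{sec:leading}

In this section we draw the consequences of Theorem \ref{Thm:uniform}. As $\Lambda(\wedge^r\rho)\leq r\Lambda(\rho)$, statements on the whole spectrum reduce to statements on the top exponent.

\subsection{Proof of Corollary \ref{Cor:sequences}}

The quantities $\Lambda_k^{-1}\log\norm{\rho_k(g)}$ are $O(\abs g)$, uniformly in $k$. For fixed $n$, dominated convergence shows that $\Lambda_k^{-1}\sE\log\norm{\rho_k(g_n)}$ tends to $\sE\lambda(g_n)$. By Theorem \ref{Thm:uniform}, every cluster value of $\chi(\rho_k)/\Lambda_k$ lies within $O(\e_n)$ of $\frac1n\sE\lambda(g_n)$. It remains to let $n\to\infty$. \qed

\subsection{Proof of Theorem \ref{Thm:main}}

From now on we write $L=\log\abs t^{-1}$. For a family $\rho:G\to\GL(d,\mm)$, we have $\Lambda(\rho_t)=O(L)$ as $t\to0$. For every $g\in G$ we also have $L^{-1}\log\norm{\rho_t(g)}\to\log\norm{\rho(g)}_\na$. Applying Corollary \ref{Cor:sequences} along any sequence $t_k\to0$ gives $\chi_1(t)/L\to\chi_{1,\na}$. The same argument for $\wedge^r\rho$ treats $\chi_1+\cdots+\chi_r$, and the theorem follows by subtraction. \qed

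\subsection{Proof of Corollary \ref{Cor:holder}}

It is enough to consider $\chi_1$. Here the constants may depend on $\Lambda$. A telescoping sum gives $\norm{\rho(g)-\rho'(g)}\leq\delta\abs g\,e^{\Lambda\abs g}$, whence
\[
\big\vert\log\norm{\rho(g)}-\log\norm{\rho'(g)}\big\vert\leq\min\big(2\Lambda\abs g,\ \delta e^{3\Lambda\abs g}\big).
\]
Put $s_n=\sum_{i\leq n}\abs{\gamma_i}\geq\abs{g_n}$ and $b=\sE\abs{\gamma_1}$. When $s_n\leq2bn$ we use the second bound. Otherwise we use the first one, together with $s_n\leq2(s_n-bn)$ and $\sE\abs{s_n-bn}\leq Cn^{1/p}$. Since $\theta<1-1/p$, Theorem \ref{Thm:uniform} yields
\[
\abs{\chi(\rho)-\chi(\rho')}\leq Cn^{-\theta}+\delta e^{6\Lambda bn}.
\]
We conclude by taking $n=\lceil(12\Lambda b)^{-1}\log\delta^{-1}\rceil$. \qed

\section{Degenerations: the error term}\label{sec:error}

In this section the constants may depend on the meromorphic family under consideration, but not on $t$ or $g$. The parameter $t$ is always assumed to be small, and $L=\log\abs t^{-1}$.

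We start with an upper bound valid for every $\rho:G\to\GL(d,\mm)$. The integer $k=\log\norm{\rho(g)}_\na$ satisfies $\abs k\leq C\abs g$. The matrix $t^k\rho_t(g)$ is holomorphic on a fixed closed disk, and bounded by $e^{C\abs g}$ on its boundary. By the maximum principle, $\log\norm{\rho_t(g)}\leq kL+C\abs g$. Applying this to the exterior powers and averaging, we obtain
\begin{equation}\label{eq:upper}
\sum_{i=1}^r\chi_i(t)\leq L\sum_{i=1}^r\chi_{i,\na}+C,\qquad1\leq r\leq d.
\end{equation}

\subsection{Proof of Theorem \ref{Thm:no rate}}

For $\phi\in\R\setminus\pi\Q$, consider the family
\[
\rho_t(\mathsf a)=\begin{pmatrix}t^{-1}&0\\0&t\end{pmatrix},\qquad\rho_t(\mathsf b)=R_\phi=\begin{pmatrix}\cos\phi&-\sin\phi\\\sin\phi&\cos\phi\end{pmatrix}.
\]
It is non-elementary, because $\rho(\mathsf a)$ and $\rho(\mathsf{bab}^{-1})$ are hyperbolic and have no common eigenvector.

Let $w$ be a positive word in which $\mathsf a$ occurs $k$ times. Then $t^k\rho_t(w)$ is polynomial in $t$. Its value at $0$ is a product of powers of $R_\phi$ and of $\Pi=\diag(1,0)$. Since $\Pi R_\phi^j\Pi=\cos(j\phi)\Pi$ and $\cos(j\phi)\neq0$, this value is nonzero. So $\log\norm{\rho(w)}_\na=k$, and $\chi_{1,\na}=1/2$.

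On the complex side, we have $\log\norm{\rho_t(w)}\leq kL$, and
\[
\rho_t(\mathsf{ab}^q\mathsf a)=\begin{pmatrix}t^{-2}\cos q\phi&-\sin q\phi\\\sin q\phi&t^2\cos q\phi\end{pmatrix}.
\]
Suppose that $\abs t\leq1/2$ and $\abs{\cos q\phi}\leq\abs t^2$. Then this matrix has norm at most $2\leq e^L$. Thus one of the words of length $n=q+2$ saves at least $L$ over the bound $kL$, and
\begin{equation}\label{eq:drop}
\chi_1(t)\leq\frac1n\,\sE\log\norm{\rho_t(g_n)}\leq\Big(\frac12-\frac{2^{-q-2}}{q+2}\Big)L.
\end{equation}

Choose numbers $t_q\in(0,1/2]$ tending to $0$, with $\omega(t_q)\leq2^{-q-2}/(q+2)$. The open set $O_q=\{\phi:\abs{\cos q\phi}<t_q^2\}$ meets every interval of length greater than $\pi/q$. By Baire's theorem, some $\phi\notin\pi\Q$ belongs to $O_q$ for infinitely many $q$. For these $q$, the inequality \eqref{eq:drop} at $t=t_q$ is the one we want. \qed

\subsection{Proof of Theorem \ref{Thm:algebraic}}

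We now assume that (M${}^{\exp}$) holds and that the support of $\mu$ generates $G$. The main case is the following one.

\begin{prop}\label{prop:irreducible}
Let $\rho:G\to\GL(d,\malg)$ be absolutely irreducible, with $d=1$ or $\chi_{1,\na}>\chi_{2,\na}$. Then $\chi_1(t)=\chi_{1,\na}L+c_1+O(\abs t^\alpha)$ for some $c_1\in\R$ and $\alpha>0$.
\end{prop}

We admit this for the moment. Let $\rho$ and $r$ be as in the second part of Theorem \ref{Thm:algebraic}, and put $\tau=\wedge^r\rho$. If $r<d$, then $\chi_1(\tau_t)-\chi_2(\tau_t)=\chi_r(t)-\chi_{r+1}(t)$. So by Theorem \ref{Thm:main} the top non-Archimedean exponent of $\tau$ is simple. This is trivially true as well if $r=d$.

By Puiseux's theorem, every finite extension of $\Q(t)$ embeds in $\malg$ after a substitution $t\mapsto t^\nu$. Such a substitution does not affect the form of \eqref{eq:expansion}. After performing one and conjugating $\tau$ over $\malg$, we may assume that $\tau$ is block triangular with absolutely irreducible diagonal blocks.

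The Lyapunov spectrum of a block triangular complex representation is the union, with multiplicities, of the spectra of its diagonal blocks (apply \cite[Lemma 3.6]{FK} to the exterior powers). By Theorem \ref{Thm:main}, the same holds for the non-Archimedean spectrum of $\tau$. So exactly one block $\tau'$ carries the top non-Archimedean exponent, and this exponent is simple for $\tau'$. By Theorem \ref{Thm:main} again, $\chi_1(\tau_t)=\chi_1(\tau'_t)$ for small $t$. Proposition \ref{prop:irreducible} applied to $\tau'$ now gives \eqref{eq:expansion}.

For the first part of the theorem, set $E_r(t)=\sum_{i\leq r}(\chi_i(t)-\chi_{i,\na}L)$ for $0\leq r\leq d$. All these functions are bounded from above, by \eqref{eq:upper}. They are bounded when $r=0$, when $r=d$ and when $\chi_{r,\na}>\chi_{r+1,\na}$. Between two consecutive indices of this kind, $r\mapsto E_r(t)$ is concave, hence bounded from below. So every $E_r$ is bounded, and so is $E_i-E_{i-1}$. \qed

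\subsection{Uniform contraction}

In the rest of the paper $\rho$ is as in Proposition \ref{prop:irreducible}. We write $\chi_\na=\chi_{1,\na}$, and for a unit vector $v\in\C^d$ we put
\[
\Phi_n(t,v)=\sE\log\norm{\rho_t(g_n)v}.
\]
We first show that all vectors grow at nearly the maximal rate, uniformly in $t$.

\begin{lem}\label{lem:all vectors}
For every $\e>0$ there are $n$ and $t_0>0$ such that $\Phi_m(t,v)\geq(\chi_\na-\e)mL$ for all $m\geq n$, all $0<\abs t<t_0$ and all unit vectors $v$.
\end{lem}

\begin{proof}
By Burnside's theorem, there is a finite set $U\subset\Gamma$ whose image spans the algebra of $d\times d$ matrices over $\mm$. Expressing the elementary matrices in terms of $\rho(U)$, we get
\begin{equation}\label{eq:burnside}
\max_{u\in U}\norm{x\rho_t(u)v}\geq\abs t^C\norm x
\end{equation}
for every complex matrix $x$ and every unit vector $v$.

Let $\e'>0$. Apply Kingman's theorem to $\gamma_n\cdots\gamma_1$ and to $\gamma_1\cdots\gamma_n$. For large $n$, with probability at least $3/4$,
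\[
\log\norm{\rho(g_n)}_\na\geq(\chi_\na-\e')n\quad\text{and}\quad\log\norm{\rho(g_{n,j})}_\na\leq\chi_\na(n-j)+\e'n\ \text{ for all }j\leq n.
\]
Select finitely many such trajectories, of total probability at least $1/2$. For small $t$ they satisfy the same inequalities with $L^{-1}\log\norm{\rho_t(\cdot)}$ in place of $\log\norm{\rho(\cdot)}_\na$ and $2\e'$ in place of $\e'$.

Fix a unit vector $v$. By \eqref{eq:burnside} there is $u\in U$ such that, with probability at least $1/(2\#U)$, the trajectory is a selected one and $\norm{\rho_t(g_nu)v}\geq\abs t^C\norm{\rho_t(g_n)}$. In that case, for all $j\leq n$,
\[
\log\norm{\rho_t(g_ju)v}\geq\log\norm{\rho_t(g_nu)v}-\log\norm{\rho_t(g_{n,j})}\geq(\chi_\na j-4\e'n-C)L.
\]
So Lemma \ref{lem:restart} applies to the Hermitian norm, with $a=\chi_\na L$, $K=CL$ and $R=(4\e'n+C)L$. For $m\geq n$ it gives $\Phi_m(t,v)\geq mL\big(\chi_\na-C\e'-C\ell_n/n\big)$, where $C$ does not depend on $\e'$ or $n$. It suffices to choose $\e'$ small and then $n$ large.
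\end{proof}

The next step is Le Page's contraction argument \cite{LP}, with a H\"older exponent of order $1/L$.

\begin{lem}\label{lem:mixing}
There is $\kappa\in(0,1)$ such that for all small $t$, all $n\geq1$ and all unit vectors $v$,
\[
\abs{\Phi_{n+1}(t,v)-\Phi_n(t,v)-\chi_1(t)}\leq CL\kappa^n.
\]
\end{lem}

\begin{proof}
For $d=1$ the left hand side vanishes, so let $d\geq2$. We let $G$ act through $\rho_t$ on the projective space. This space has diameter $1$ for the distance $\dist(x,y)=\norm{x\wedge y}/(\norm x\norm y)$.

Let $\e=(\chi_{1,\na}-\chi_{2,\na})/5$. Fix $m\geq1/\e$ so large that, for small $t$, the conclusion of Lemma \ref{lem:all vectors} holds and
\[
\sE\log\norm{\wedge^2\rho_t(g_m)}\leq(\chi_{1,\na}+\chi_{2,\na}+2\e)mL.
\]
For $x\neq y$, the variable $V=L^{-1}\log\big(\dist(g_mx,g_my)/\dist(x,y)\big)$ then satisfies $\sE V\leq-\e m\leq-1$ and $\abs V\leq C\abs{g_m}$. By (M${}^{\exp}$), for every small enough $\beta>0$, independently of $t$, $x$ and $y$,
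\[
\sE e^{\beta V}\leq1-\beta+\beta^2\,\sE\big(V^2e^{\beta\abs V}\big)\leq1-\beta/2.
\]
Iterating, we find $\kappa<1$ such that
\begin{equation}\label{eq:contraction}
\sE\dist(g_nx,g_ny)^{\beta/L}\leq C\kappa^n.
\end{equation}

Choose unit representatives with $\norm{x-y}\leq\sqrt2\dist(x,y)$. Recall that $\log(1+z)\leq z^s/s$ for $z\geq0$ and $0<s\leq1$. For $h=\rho_t(g)$ this gives
\[
\big\vert\log\norm{hx}-\log\norm{hy}\big\vert\leq\log\big(1+\sqrt2\norm h\norm{h^{-1}}\dist(x,y)\big)\leq\frac{CL}\beta\,e^{C\beta\abs g}\dist(x,y)^{\beta/L}.
\]
We fix $\beta$ so small that $e^{C\beta\abs g}$ is $\mu$-integrable. Then the function $\psi(x)=\Phi_1(t,x)$ on the projective space satisfies $\abs{\psi(x)-\psi(y)}\leq CL\dist(x,y)^{\beta/L}$.

Now $\Phi_{n+1}(t,v)-\Phi_n(t,v)=\sE\psi(g_nv)$. By \eqref{eq:contraction}, this differs from $\sE\psi(g_nw)$ by at most $CL\kappa^n$, whatever $w$ is. By the Markov property, it also differs from $\sE\psi(g_{n+j}w)$ by at most $CL\kappa^n$ for all $j\geq0$. Averaging over $0\leq j<J$, we get
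\[
\Big\vert\Phi_{n+1}(t,v)-\Phi_n(t,v)-\frac{\Phi_{n+J}(t,w)-\Phi_n(t,w)}J\Big\vert\leq CL\kappa^n.
\]
The average of $\log\norm{hw}$ over the unit sphere equals $\log\norm h+O(1)$, uniformly in $h$. We conclude by averaging over $w$ and letting $J\to\infty$.
\end{proof}

\subsection{A Liouville inequality}

This is the only place where algebraicity is really used. Let $v$ be the first vector of the canonical basis. For $g\in G$ write
\[
\rho_t(g)v=t^{-k(g)}\big(b(g)+f_g(t)\big),
\]
where $k(g)\in\Z$, $b(g)\in\C^d\setminus\{0\}$, and $f_g$ is holomorphic with $f_g(0)=0$.

\begin{lem}\label{lem:liouville}
We have $\abs{k(g)}\leq C\abs g$, $\big\vert\log\norm{b(g)}\big\vert\leq C\abs g$ and $\norm{f_g(t)}\leq\abs t\,e^{C\abs g}$.
\end{lem}

\begin{proof}
The first bound holds because $\norm{\rho(g)^{\pm1}}_\na\leq e^{C\abs g}$. The upper bounds for $b(g)$ and $f_g$ follow from the maximum principle and the Schwarz lemma on a fixed disk. It remains to bound $b(g)$ from below.

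Choose $k_0\geq0$ such that $t^{k_0}\rho_t(s)$ is holomorphic for all $s\in S$. The entries of these matrices are power series that are algebraic over $\Q(t)$. By Eisenstein's theorem (see \cite{DvdP}), their coefficients lie in a number field $F$, and there is an integer $q\geq1$ such that $q^{j+1}$ times the coefficient of $t^j$ is always an algebraic integer. In a product of $l$ such matrices, the coefficient of $t^j$ becomes integral after multiplication by $q^{j+l}$. If $g$ is a word of length $l\leq\abs g$, the vector $b(g)$ occurs at the index $j=k_0l-k(g)\leq C\abs g$. So $q^{l'}b(g)$ has integral entries for some $0\leq l'\leq C\abs g$.

Let $\iota:F\to\C$ be an embedding. Applying $\iota$ to all the coefficients gives series that are still algebraic over $\Q(t)$, hence convergent. They define another meromorphic family, whose leading vectors are the $\iota(b(g))$. The upper bound already proved shows that $\norm{\iota(b(g))}\leq e^{C\abs g}$. Since the conjugates of a nonzero algebraic integer have a product of modulus at least $1$, we obtain $\norm{b(g)}\geq e^{-C\abs g}$.
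\end{proof}

\subsection{Proof of Proposition \ref{prop:irreducible}}

By Lemma \ref{lem:liouville}, there is $\delta>0$ such that
\[
\log\norm{\rho_t(g)v}-k(g)L-\log\norm{b(g)}
\]
is $O(\abs t^{1/2})$ when $\abs g\leq\delta L$. For arbitrary $g$ it is $O(L\abs g)$. By (M${}^{\exp}$) and the exponential Markov inequality, there is $\delta'>0$ such that $\sE\big(\abs{g_n}\mathbf 1_{\abs{g_n}>\delta L}\big)\leq C\abs t^{\delta'}$ whenever $n\leq\delta'L+2$. For such $n$, and for some $\alpha_0>0$, we therefore have
\[
\Phi_n(t,v)=L\,\sE k(g_n)+\sE\log\norm{b(g_n)}+O(\abs t^{\alpha_0}).
\]
Put $k_n=\sE k(g_{n+1})-\sE k(g_n)$ and $b_n=\sE\log\norm{b(g_{n+1})}-\sE\log\norm{b(g_n)}$. By Lemma \ref{lem:mixing},
\[
\chi_1(t)=k_nL+b_n+O\big(L\kappa^n+\abs t^{\alpha_0}\big)\qquad\text{for }n\leq\delta'L+1.
\]
Fix $n$, divide by $L$ and let $t\to0$. Theorem \ref{Thm:main} shows that $k_n=\chi_\na+O(\kappa^n)$. Hence
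\begin{equation}\label{eq:final}
\chi_1(t)-\chi_\na L=b_n+O\big(L\kappa^n+\abs t^{\alpha_0}\big)\qquad\text{for }n\leq\delta'L+1.
\end{equation}
For large $n$, take $t=e^{-n/\delta'}$ and compare \eqref{eq:final} for $n$ and $n+1$. We see that $b_{n+1}-b_n$ is exponentially small in $n$. So $b_n$ converges exponentially fast to some $c_1\in\R$. Finally, for any small $t$, taking $n=\lfloor\delta'L\rfloor$ in \eqref{eq:final} gives $\chi_1(t)=\chi_\na L+c_1+O(\abs t^\alpha)$ for some $\alpha>0$. \qed

\end{document}
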